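# Small-time global exact controllability of the Schrödinger equation with a single control

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Schrödinger equation on an interval, with Dirichlet conditions and one real control multiplying a smooth dipole moment $\mu$. We prove that any unit vector of $H^3_{(0)}$ can be steered exactly to any other in any time $T>0$, under three explicit and generic conditions on $\mu$. For analytic $\mu$ the conditions are also necessary. In particular, a particle in a box driven by one uniform electric field has no minimal control time.

## 1. Introduction

Let $V,\mu\in C^\infty([0,\pi];\mathbb R)$. We study
$$i\partial_t\psi=(-\partial_x^2+V)\psi+u(t)\mu(x)\psi,\qquad \psi(t,0)=\psi(t,\pi)=0. \tag{1}$$
For $L^2$ controls the natural state space [BL] is
$$\mathcal S=\{\psi\in H^3(0,\pi):\ \psi=\psi''=0\text{ at }0\text{ and }\pi,\ \|\psi\|_{L^2}=1\}.$$
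We call (1) *small-time globally exactly controllable* if, for all $T>0$ and $\psi_0,\psi_1\in\mathcal S$, some $u\in L^2((0,T);\mathbb R)$ steers $\psi(0)=\psi_0$ to $\psi(T)=\psi_1$.

**Theorem 1.** *Assume that*

* **(A)** $(\mu'(0),\mu'(\pi))\ne(0,0)$;
* **(B)** $\mu(\pi-\cdot)\not\equiv\mu$;
* **(C)** *the set $\{\mu'=0\}$ has measure zero.*

*Then (1) is small-time globally exactly controllable, for every $V$. Conversely, if (1) is small-time globally exactly controllable, then (A) and (B) hold and $\{\mu'=0\}$ has empty interior.*

The only case left undecided is a nowhere dense critical set of positive measure.

**Corollary 2.**

1. *Small-time global exact controllability holds for $\mu(x)=x$, and for an open dense set of $\mu\in C^\infty$.*
2. *Replace $u\mu$ by $\sum_{j=1}^q u_j\mu_j$, with $q\ge1$ and each $\mu_j$ analytic on $[0,\pi]$. The system is small-time globally exactly controllable if and only if some $\mu_j$ satisfies (A) and some $\mu_k$ satisfies (B).*

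For the first point, take non-symmetric Morse functions with $\mu'(0)\mu'(\pi)\neq0$. For the second, some linear combination satisfies (A) and (B), hence (C). The necessity proofs in §2.4 apply unchanged to several inputs.

### Previous results

*Local results.* Beauchard and Laurent [BL] proved local exact controllability near the ground state, in any time, when the linearized system is controllable. When it is not, quadratic terms can obstruct small-time controllability with small controls [Co, BM, Bo1]. Local controllability has been recovered from a cubic term [Bo2], from a quadratic term with two controls (Gherdaoui [Gh]), and from a quadratic term with one control in a Neumann problem [BMP].

*Large time.* Global exact controllability is known for generic $\mu$ and smoother states [N1, MN]. The case $V=0$, $\mu=x$ is Rouchon's moving box [Ro]. It is exactly controllable in large time near the ground state [Be] and between eigenstates [BC]. Coron [Co] showed that small controls need a positive minimal time.

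*Small time, global.* Building on [DN], Beauchard and Pozzoli [BP1, BP2] proved small-time approximate controllability on $\mathbb T^d$ and $\mathbb R^d$ with several specially chosen potentials. The strongest exact results concern the circle, and also cover nonlinear equations. Nersesyan [N2] proves small-time global exact controllability in $H^2$ for $V=0$. Buffe, Duca and Robert [BDR] treat a class of non-vanishing states, and eigenmodes. Both use five controls, two of them with singular potentials. With one control, small-time approximate controllability was known for the drift $|\Delta|^\alpha$, $\alpha>5/2$ [BCC].

To my knowledge, Theorem 1 is the first small-time global controllability result, exact or approximate, for a Schrödinger operator $-\Delta+V$ with a single control. The controls are large, as the obstructions above require. So the theorem does not contain the small-control statements of [Gh, Bo2]. It shows that Lie bracket conditions of that kind are unnecessary once large controls are allowed.

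### Idea of the proof

A strong kick sends almost all the mass to levels $n\approx M\gg1$. There, a field with many frequencies couples one level to many others at once. An integer has few representations as a sum or difference of two squares, so unwanted resonances are weak, and prescribed rotations can be performed in a time that tends to $0$ as $M\to\infty$. The quadratic term behind the local obstructions is large, but on high levels it acts as a scalar phase.

We gather the state into twelve levels and use them to absorb the high-frequency error. We then move these levels down, scale by scale, in summable time. At the last scale the error is so small in $H^3$ that a contraction removes it. Brouwer's theorem joins two such states exactly.

Several ingredients are classical. The first conjugation in §4 is the gauge transformation of [BM], and the second is a truncated Kramers–Henneberger transformation. The space-time norms and the use of the divisor bound come from Bourgain [Bg]; see also [BDR]. Coupling one level to a superposition is the "bright state" idea of Morris and Shore [MS]. Control in projection followed by Brouwer's theorem is used in [Bo2, Gh].

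## 2. Preliminaries

Let $H=-\partial_x^2+V$ with Dirichlet conditions. Adding a constant to $V$, we assume $H\ge1$. We may also assume $T\le1$. The eigenvalues are simple, and the real normalized eigenfunctions satisfy, uniformly in $x$,
$$\lambda_n=n^2+O(1),\qquad \varphi_n=\sqrt{2/\pi}\,\sin nx+O(1/n),\qquad \varphi_n'=\sqrt{2/\pi}\,n\cos nx+O(1).$$
In particular $|\lambda_n-\lambda_k|\asymp|n^2-k^2|$.

We identify $f$ with its coefficients $f_n=\langle f,\varphi_n\rangle$, and say that $f$ *lives on* $\Sigma$ if $f_n=0$ for $n\notin\Sigma$. Spectral projections are written $\Pi_{\le R}$ and $\Pi_{>R}$. The space $\mathcal H^s$ has norm $\|f\|_s^2=\sum n^{2s}|f_n|^2$, and $\|f\|=\|f\|_0$. Thus $\mathcal S$ is the set of unit vectors lying in $\mathcal H^3$.

The *even and odd parts* of $f$ refer to the parity of $n$. Put $\operatorname{par}f=\sum(-1)^{n+1}|f_n|^2$ and $\sigma f(x)=f(\pi-x)$. Then
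$$|\operatorname{par}f-\langle\sigma f,f\rangle|\lesssim\|f\|\sum_n|f_n|/n. \tag{2}$$

Throughout, $\eta=10^{-5}$ and $M$ is a sufficiently large parameter. Implied constants never depend on $M$. We write $A\lessapprox B$ if $A\lesssim_\varepsilon M^\varepsilon B$ for every $\varepsilon>0$. A number is *negligible* if it is $O(M^{-\infty})$, and a vector is negligible if its $\mathcal H^3$ norm is. Our Fourier transform is $\hat w(\omega)=\int w(t)e^{i\omega t}dt$.

### 2.1 Matrix elements

Set
$$P=i[\mu,H]=i(2\mu'\partial_x+\mu''),\qquad Q=(\mu')^2,\qquad D_{nk}=(\lambda_n-\lambda_k)^2\langle\mu\varphi_k,\varphi_n\rangle .$$
Integration by parts gives
$$D_{nk}=2\big[\mu'\varphi_n'\varphi_k'\big]_0^\pi-4\int\mu''\varphi_n'\varphi_k'+\int(\mu''''+2\mu'V')\varphi_n\varphi_k .$$
Using this formula also with $Q$ in place of $\mu$, we get
$$|D_{nk}|\lesssim nk,\qquad |P_{nk}|\lesssim p_{nk}:=\frac{\min(n,k)}{1+|n-k|},\qquad |Q_{nk}|\lesssim q_{nk}:=\frac{\min(n,k)}{\max(n,k)(1+|n-k|)^2}. \tag{3}$$

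Let $\gamma_n^\pm=\pm\mu'(\pi)\varphi_n'(\pi)-\mu'(0)\varphi_n'(0)$. By the Riemann–Lebesgue lemma,
$$D_{nk}=\sqrt{8/\pi}\,k\,\gamma_n^{(-1)^k}+o(nk)\quad\text{as }\min(k,|n-k|)\to\infty. \tag{4}$$
Under (A), we have $\max_\pm|\gamma_n^\pm|\gtrsim n$ for all $n$, and we can fix $p_*\in\{0,1\}$ with $(-1)^{p_*}\mu'(\pi)\ne\mu'(0)$. For each sign, $|\gamma_n^\pm|\gtrsim n$ for all large $n$ with $(-1)^{n+p_*}=\pm1$. Hence
$$|D_{nk}|\gtrsim nk\quad\text{if }n-k\equiv p_*\ (\mathrm{mod}\ 2)\text{ and }n,\ k,\ |n-k|\text{ are large}. \tag{5}$$

### 2.2 The propagator

For $u$ supported in $[t_1,t_2]$, let $S[u]=e^{it_2H}U(t_2,t_1)e^{-it_1H}$, where $U$ is the unitary propagator of (1). Concatenating controls multiplies these operators. Also
$$S[u(\cdot-t_0)]=e^{it_0H}S[u]e^{-it_0H}. \tag{6}$$
Since $e^{it_0H}$ only changes the phases of the coefficients, the constructions below can be started at any time.

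If $f\in\mathcal H^3$, then $H(\mu f)$ belongs to $H^1$ and equals $-2\mu'f'$ at the endpoints. Integrating by parts,
$$(\mu f)_n=2\lambda_n^{-2}\big[\mu'f'\varphi_n'\big]_0^\pi+(\mathcal Rf)_n,\qquad \mathcal R\text{ bounded on }\mathcal H^3. \tag{7}$$
With the upper Ingham inequality, this gives the smoothing estimate of [BL]:
$$\Big\|\int_0^1u(t)e^{itH}\mu f(t)\,dt\Big\|_3\lesssim\|u\|_{L^2}\sup_t\|f(t)\|_3 .$$
So (1) is well posed in $\mathcal H^3$. The map $u\mapsto S[u]$ is continuous from $L^2(0,1)$ to the bounded operators on $\mathcal H^3$, and analytic near $0$. Its differential at $0$ is
$$\mathcal L[u]_{nk}=-i\langle\mu\varphi_k,\varphi_n\rangle\,\hat u(\lambda_n-\lambda_k),\qquad\text{so that}\qquad \mathcal L[a'']_{nk}=iD_{nk}\,\hat a(\lambda_n-\lambda_k). \tag{8}$$

**Lemma 3.**

(a) *For $s=-1,1,2$, we have $\|\psi(t)\|_s\lesssim(1+\|u\|_{L^1})^{|s|}\|\psi(0)\|_s$.*

(b) *If $u\in C_c^\infty(\mathbb R)$ and $\|u^{(j)}\|_{L^1}\lesssim\Omega^j$ for $1\le j\le k$, then for all real $\lambda$,*
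$$\|(H-\lambda)^kS[u]f\|\lesssim_k\sum_{j=0}^k\Omega^{k-j}\|(H-\lambda)^jf\|.$$

*Proof.* (a) We have $\frac d{dt}\langle H\psi,\psi\rangle=u\langle P\psi,\psi\rangle$, which gives $s=1$. The function $H\psi$ solves (1) with source $u[H,\mu]\psi$, which gives $s=2$. Duality gives $s=-1$.

(b) By Duhamel's formula and unitarity, the $j$-th derivative of $u\mapsto S[u]$ on $L^1$ has norm at most $\|\mu\|_\infty^j$. Now differentiate $k$ times, at $t_0=0$, the identity $e^{it_0(H-\lambda)}S[u]f=S[u(\cdot-t_0)]e^{it_0(H-\lambda)}f$. ∎

### 2.3 Envelopes and counting

Fix $\chi\ge0$, supported in $[0,1]$, with $\int\chi=1$ and of Gevrey order less than $3/2$. Then $|\hat\chi(\xi)|\lesssim e^{-2|\xi|^{2/3}}$. For $0<\tau\le1$ define $\chi_{n,\tau}$, as in the moment method [FR], by
$$\hat\chi_{n,\tau}(\xi)=\hat\chi(\tau\xi)\prod_{k\ne n}\Big(1-\frac{\xi}{\lambda_k-\lambda_n}\Big).$$
Since $|\lambda_k-\lambda_n|\gtrsim|k-n|^2$, the product is at most $e^{C\sqrt{|\xi|}}$ on $\mathbb C$, uniformly in $n$. By the Paley–Wiener theorem and Young's inequality, $\chi_{n,\tau}$ is smooth and supported in $[0,\tau]$, and
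$$\hat\chi_{n,\tau}(\lambda_k-\lambda_n)=\delta_{nk},\qquad|\hat\chi_{n,\tau}(\xi)|\lesssim e^{C\tau^{-2}}e^{-|\tau\xi|^{2/3}}\quad(\xi\in\mathbb R). \tag{9}$$

We use the classical divisor bound in $\mathbb Z$, $\mathbb Z[i]$ and $\mathbb Z[\sqrt2]$, in the following form.

**(D)** *For $d\in\{1,-1,-2\}$ and an integer $l\neq0$, the equation $j^2+dk^2=l$ has $O_\varepsilon(R^\varepsilon)$ solutions with $1\le j,k\le R$, uniformly in $l$.*

Summing over $l$ gives, uniformly in $y\in\mathbb R$,
$$\sum_{j,k\le R}\frac1{1+|y-\lambda_j-\lambda_k|}+\sum_{\substack{j,k\le R\\ j\ne k}}\frac1{1+|y+\lambda_j-\lambda_k|}\lesssim_\varepsilon R^\varepsilon. \tag{10}$$

### 2.4 The converse in Theorem 1

If (A) fails, (7) shows that $\mu$ is bounded on $\mathcal H^3$. By [BMS, Theorem 3.6], the set reachable from a given state with $L^2$ controls then lies in a countable union of compact subsets of $\mathcal H^3$. By Baire's theorem it is not all of $\mathcal S$.

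If (B) fails, $\sigma$ commutes with $-\partial_x^2+u\mu$, so $|\frac d{dt}\langle\sigma\psi,\psi\rangle|\le2\|V\|_\infty$. A symmetric state cannot become antisymmetric in small time.

If $\mu=c$ on an interval, take a unit vector $f\in C_c^\infty$ supported in it, as in [BBS]. The solution starting at $f$ satisfies $\|\psi(T)-e^{-ic\int u}f\|\le T\|Hf\|$. It cannot become orthogonal to $f$ in small time.

From now on we assume (A), (B) and (C).

## 3. Reaching high frequencies

By (B), the function $\mu_o=\mu-\sigma\mu$ is not constant. Fix a nonzero $\zeta_0\in C_c^\infty(0,\pi)$, supported in $\{\mu_o'\ne0\}$, with $0\le\zeta_0\le1$ and $\sigma\zeta_0=\zeta_0$.

**Lemma 4.** *Let $\psi_0\in\mathcal S$, $\Lambda=M^{1-\eta/2}$, $u(t)=\Lambda M\chi(Mt)$ and $\psi^M=S[u]\psi_0$. As $M\to\infty$,*
$$\|\Pi_{\le M^{1-\eta}}\psi^M\|\to0,\qquad\limsup|\operatorname{par}\psi^M|\le1-\int\zeta_0|\psi_0|^2 .$$
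*If $\psi_0$ lives on a finite set, then $\Pi_{>M}\psi^M$ is negligible.*

*Proof.* The last claim follows from Lemma 3(b) with $\Omega=\Lambda M=M^{2-\eta/2}$.

By Lemma 3(a), $\|\psi(t)\|_s\lesssim\Lambda^s$ for $s=1,2$. Let $v(t)=\int_0^tu$ and $\zeta\in C_c^\infty(0,\pi)$, and put $Y=\zeta(\partial_x+iv\mu')$. Then $Y\psi$ solves (1) with source $[Y,H]\psi$, which is $O(\Lambda^2)$ in $L^2$. The control lasts $1/M=o(1/\Lambda)$. So $f=\psi(1/M)$ satisfies
$$f'/\Lambda+i\mu'f\to0\quad\text{in }L^2_{\rm loc}(0,\pi). \tag{11}$$
For every smooth $\zeta$ we also have $|\frac d{dt}\int\zeta|\psi|^2|\lesssim\Lambda$. Hence $\int\zeta|f|^2\to\int\zeta|\psi_0|^2$.

Let $\zeta\in C_c^\infty(0,\pi)$ be supported in $\{\mu'\ne0\}$. By (11), $\zeta f=i\zeta f'/(\Lambda\mu')+o(1)$. Therefore
$$\|\Pi_{\le M^{1-\eta}}\zeta f\|\lesssim M^{1-\eta}/\Lambda+o(1)\to0 .$$
Moreover $\|(1-\zeta)f\|\to\|(1-\zeta)\psi_0\|$, which can be made arbitrarily small by (C). This proves the first claim, since $|f_n|=|\psi^M_n|$.

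By (11), $F=f\,\overline{\sigma f}$ satisfies $F'/\Lambda+i\mu_o'F\to0$ in $L^1_{\rm loc}$. An integration by parts gives $\int\zeta_0F\to0$. Also $|\int(1-\zeta_0)F|\le\int(1-\zeta_0)|f|^2$. Now use (2) and the first claim. ∎

**Lemma 5.** *Any $\psi_0\in\mathcal S$ can be steered, in any positive time, to a state living on a finite set.*

*Proof.* By (9), $\zeta_0e^{-itH}\psi_0$ cannot vanish on a whole time interval. So we may wait briefly and apply Lemma 4. We obtain $f\in\mathcal S$ with a nonzero even and a nonzero odd coefficient, both of index as large as we wish. By §2.1 and (9), neither of the continuous functions
$$b^\pm(t)=\sum_k\gamma_k^\pm f_ke^{-i\lambda_kt}$$
vanishes on a whole time interval.

Fix $T'>0$ and consider the map $\Xi(u)=\big(n^3(S[u]f)_n\big)_{n>n_0}$ from $L^2((0,T');\mathbb R)$ to $\ell^2$. By (7), its differential at $0$ is a nonzero constant times
$$u\mapsto\Big(\int u(t)\,b^{(-1)^n}(t)\,e^{i\lambda_nt}dt\Big)_{n>n_0},$$
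up to an operator of norm $o(1)$ as $n_0\to\infty$. Here we use that the free trajectory on $[0,T']$ is compact in $\mathcal H^3$. The real adjoint of the displayed map is $y\mapsto\operatorname{Re}F_y$, where $F_y=\sum_{n>n_0}\bar y_nb^{(-1)^n}e^{i\lambda_nt}$.

For $w\in C_c(0,T')$, the matrices $(\hat w(\lambda_n-\lambda_k)\mathbf 1_{n\ne k})$ and $(\hat w(\lambda_n+\lambda_k))$, restricted to $n,k>n_0$, tend to $0$ in norm. This follows from Schur's test for smooth $w$, and then from the upper Ingham inequality in general. So for a fixed nonzero $\zeta\in C_c(0,T')$ with $0\le\zeta\le1$,
$$\int\zeta\,|\operatorname{Re}F_y|^2=\frac12\sum_n|y_n|^2\int\zeta\,|b^{(-1)^n}|^2+o(1)\|y\|^2\gtrsim\|y\|^2 .$$
Thus $d\Xi(0)$ has a right inverse bounded uniformly for large $n_0$. The second derivative of $\Xi$ is uniformly bounded near $0$, and $\Xi(0)\to0$. By the contraction principle, $\Xi$ has a zero for large $n_0$. ∎

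## 4. The effect of one pulse

At scale $M$, put $N=M\log^2M$ and $\ell(n)=\max(1,M/n)$. On the space $\mathcal X$ of vectors living on $n\le N$, define
$$|f|_s=\big\|\big(\ell(n)^se^{n/M}f_n\big)\big\|_{\ell^2},\qquad s=-1,0,1 .$$
Operator norms are written $|\cdot|_{s\to s'}$, or $|\cdot|_s$ if $s=s'$. An operator $S_\flat$ on $\mathcal X$ is a *model* of a control $u$ if
$$\|S[u]f-S_\flat f\|_3\le O(M^{-\infty})\,|f|_0 .$$
A vector $g$ is *low* if it lives on $n\le M^{1-\eta}$. For low $g$, unitarity gives $\|S_\flat g\|\le(1+O(M^{-\infty}))\|g\|$.

For $b\perp\varphi_m$, let $X(m,b)f=f_mb-\langle f,b\rangle\varphi_m$. Then $e^{X(m,b)}$ rotates $\varphi_m$ towards $b$ by the angle $\|b\|$.

We call $(m,b)$ a *star* if $m$ and all indices $j$ with $b_j\neq0$ satisfy the following conditions:

* they lie in $(M^{1-\eta},4M]$, and $j-m\equiv p_*$ mod $2$;
* either $j-m\ge M/2$ for all such $j$, or $m-j\ge M/2$ for all such $j$.

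By (5), $|D_{jm}|\gtrsim M^{2-\eta}$ for these indices.

A *pulse* is a control $u=a''$, where
$$a(t)=2\operatorname{Re}\sum_{j\le N}\alpha_j\chi_j(t)e^{-i\Omega_jt},\qquad\Omega_j=\lambda_j-\lambda_{m(j)} . \tag{12}$$
It is supported in $[0,\tau]$. We set $v=a'$ and $c_j=\tau^{-1}N^2e^{j/M}|\alpha_j|$, and write $\|c\|$ for the $\ell^2$ norm. There are two kinds of pulses.

* **Slow pulses.** Here $\tau=\tau_M:=(\log M)^{-1/4}$ and $\chi_j=\chi_{j,\tau}$. The index $m(j)\le M$ takes at most twelve values.
* **Star pulses.** Here $M^{-1/30}\le\tau\le1$ and $\chi_j=\tau^{-1}\chi(\cdot/\tau)$. For a star $(m,b)$, we take $m(j)=m$ and $\alpha_j=b_j/(iD_{jm})$.

All our pulses have $\|c\|\lessapprox M^{1/30}$, so $|u|,|u'|,|u''|\le M^7$. By Lemma 3(b) and interpolation, any concatenation of pulses of scales at most $M$ and total duration at most $1$ satisfies
$$\|S[u]\|_{\mathcal H^s\to\mathcal H^s}\lesssim M^{14},\qquad0\le s\le4. \tag{13}$$
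In particular, negligible errors stay negligible.

**Proposition 6.** *In both cases below, the pulse has a model $S_\flat$ that depends continuously on the $\alpha_j$. The bounds hold for $s=0,1$.*

(a) *Consider a slow pulse with $\|c\|\lessapprox\delta$, where $\delta\le M^{-\eta}$ is a fixed power of $M$. Let $\mathcal L_\flat$ be the compression of $\mathcal L[u]$ to $\mathcal X$. Then*
$$|\mathcal L_\flat|_{-1\to1}\lessapprox\delta,\qquad|S_\flat-1-\mathcal L_\flat|_s\lessapprox\delta^2 .$$

(b) *Consider a star pulse with $\|c\|\lessapprox B$, where $1\le B\le M^{1/30}$ and $\tau B^2+\|c\|_\infty\lessapprox M^{-\eta}$. Then $\int v^2\lessapprox\tau B^2$ and*
$$|S_\flat-e^{-i\kappa}e^{-iK}e^{X(m,b)}|_s\lessapprox(\tau B^2)^2+\|c\|_\infty+M^{-1/3}.$$
*Here $\kappa=\frac1\pi\int Q\,dx\int v^2dt$, and $K$ is a Hermitian matrix supported in $n,k\le\sqrt M$ with $|K_{nk}|\lesssim q_{nk}\int v^2$.*

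The arithmetic enters through the next lemma. Put
$$I=[-2N^2,2N^2],\qquad G_n(\omega)=\frac{\mathbf 1_I(\omega)}{1+|\omega-\lambda_n|}.$$
Note that $G_n\lesssim n^{-2}$ for $n>2N$.

**Lemma 7.** *For $\nu\in\mathbb R$, consider the bilinear form on $L^2(\mathbb R;\ell^2)$*
$$\mathcal T_\nu(F,\tilde F)=\sum_{j\le N}\sum_{n,k}c_j\int(G_n^{1/2}\tilde F_n)(\omega)\,(G_k^{1/2}F_k)(\omega-\lambda_j+\nu)\,d\omega .$$
*The part with $n\ne j$ has norm $\lessapprox\|c\|_\infty$. The part with $n=j$ and $k$ in a set $\Sigma$ has norm at most*
$$\|c\|\Big(\sum_{k\in\Sigma}(1+|\nu-\lambda_k|)^{-1}\Big)^{1/2}.$$
*In particular $\|\mathcal T_\nu\|\lessapprox\|c\|$, uniformly in $\nu$.*

*Proof.* By Cauchy–Schwarz, the squared norm of the first part is at most
$$\|c\|_\infty^2\cdot\sup_\omega\sum_{j\le N}\sum_kG_k(\omega-\lambda_j+\nu)\cdot\sup_\omega\sum_{j\le N}\sum_{n\ne j}G_n(\omega+\lambda_j-\nu).$$
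Indices $k,n\le2N$ contribute $\lessapprox1$, by (10). Larger indices contribute $\lesssim N\sum_{k>2N}k^{-2}\lesssim1$.

For the second part, use $G_j(\omega)G_k(\omega-\lambda_j+\nu)\le(1+|\nu-\lambda_k|)^{-1}$ and Cauchy–Schwarz. ∎

*Proof of Proposition 6.*

**Step 1: normal form.** Let $P_\flat$ and $D_\flat$ be the compressions of $P$ and $D$ to $n,k\le3N$. Put $P_\sharp=P-P_\flat$ and $\mathrm{ad}=[P_\flat,\cdot\,]$.

Define $z=e^{iaP_\flat}e^{iv\mu}\psi$, which equals $\psi$ outside $(0,\tau)$. We have $e^{iv\mu}He^{-iv\mu}=H+vP+v^2Q$ and $\mathrm{ad}\,H=iD_\flat$. Hence $iz'=(H+\mathcal P(t))z$, where
$$\mathcal P=-aD_\flat+vP_\sharp+v^2Q+\mathcal P_2,\qquad \mathcal P_2=\sum_{d\ge2}\frac{(ia)^d}{d!}\mathrm{ad}^dH+\sum_{d\ge1}\frac{(ia)^d}{d!}\mathrm{ad}^d(vP_\sharp+v^2Q).$$
The following sums are elementary:
$$\sum_{l\le3N}p_{nl}\,l\lesssim nN\log N,\qquad\sum_{l\le3N}p_{nl}p_{lk}\lesssim p_{nk}N\log N,\qquad\sum_lp_{nl}q_{lk}\lesssim p_{nk}.$$
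With $L=CN\log N$, they combine with (3) to give, uniformly in $d\ge1$,
$$\begin{aligned}|(\mathrm{ad}^dH)_{nk}|&\lesssim L^{d-1}\,nk\,\mathbf 1_{n,k\le3N},\\ |(\mathrm{ad}^dP_\sharp)_{nk}|&\lesssim L^d\,p_{nk}\,\mathbf 1_{\max(n,k)>3N},\\ |(\mathrm{ad}^dQ)_{nk}|&\lesssim L^{d-1}\,p_{nk}\,\mathbf 1_{\min(n,k)\le3N}.\end{aligned}\tag{14}$$
Call a matrix $A$ *tame* if $\ell(n)\ell(k)|A_{nk}|\lesssim1+p_{nk}\mathbf 1_{n,k>2N}$. The matrices $N^{-2}L^{1-d}\mathrm{ad}^dH$ for $d\ge1$, and $L^{-d}\mathrm{ad}^dP_\sharp$ for $d\ge0$, are uniformly tame.

**Step 2: space-time norms.** Let $\varpi(\omega)=e^{\sqrt{|\omega|}/M}$ and $w^\#=\varpi|\hat w|$. The weight $\varpi$ is submultiplicative, so $(w_1w_2)^\#\le w_1^\#*w_2^\#$. With $h(\xi)=\tau e^{-|\tau\xi|^{2/3}/2}$, formula (12) and the envelope bounds of §2.3 give
$$N^2a^\#+v^\#\lessapprox\sum_\pm\sum_jc_j\,h(\pm\omega-\Omega_j). \tag{15}$$
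Consequently
$$\|v^\#\|_{L^2}^2\lessapprox\tau\|c\|^2,\qquad\varrho:=L\|a^\#\|_{L^1}\lessapprox M^{-1/2}\|c\|. \tag{16}$$
For the first bound we used that the frequencies of a star pulse are separated by more than $1/\tau$, while $1/\tau\lessapprox1$ for a slow pulse.

For a time-dependent matrix $\mathcal A$, let $[\![\mathcal A]\!]_{s\to s'}$ be the norm on $L^2(\mathbb R;\ell^2)$ of
$$\varpi\,\ell^{s'}G^{1/2}\,\mathcal F\mathcal A\mathcal F^{-1}\,G^{1/2}\ell^{-s}\varpi^{-1},$$
where $\mathcal F$ is the Fourier transform in time. We write $[\![\cdot]\!]_s$ if $s=s'$, and note that $[\![\cdot]\!]_s\le[\![\cdot]\!]_{-1\to1}$. If $\mathcal A=w(t)A$, the kernel of this operator is bounded by
$$G_n(\omega)^{1/2}\,\ell(n)^{s'}|A_{nk}|\,\ell(k)^{-s}\,w^\#(\omega-\omega')\,G_k(\omega')^{1/2}.$$
We estimate it in two ways.

*(i)* Suppose $A$ is tame and $w^\#\le\sum_\pm\sum_jc_jg(\pm\omega-\Omega_j)$ with $g\ge0$. The term $1$ in the definition of tameness gives integrals, against $g(\xi)d\xi$, of the forms $\mathcal T_{\lambda_m-\xi}$ and their transposes. Lemma 7 applies to these.

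For the other term, the matrix $p_{nk}/(nk)$ on $n,k>2N$ has row sums $\lessapprox1/M$. So it contributes $\lessapprox M^{-1}\|w^\#\|_{L^1}\lessapprox M^{-1/2}\|g\|_{L^1}\|c\|$. Altogether,
$$[\![wA]\!]_{-1\to1}\lessapprox\|g\|_{L^1}\|c\| .$$

*(ii)* Bound $w^\#$ by its supremum, and use $\int G_n\lessapprox\min(1,N^2/n^2)$. We have
$$\frac{\ell(n)}{\ell(k)}q_{nk}\le\frac1{(1+|n-k|)^2},\qquad\ell(n)\,p_{nk}\mathbf 1_{\min(n,k)\le3N}\lesssim\frac N{1+|n-k|}.$$
For $s=0,1$, Schur's test gives $[\![wA]\!]_s\lessapprox\|w^\#\|_\infty$ if $|A_{nk}|\le q_{nk}$. It gives $[\![wA]\!]_s\lessapprox M\|w^\#\|_\infty$ if $|A_{nk}|\le p_{nk}\mathbf 1_{\min(n,k)\le3N}$.

Apply (i) to the terms of $\mathcal P$ built from $H$ and $P_\sharp$, and (ii) to those built from $Q$. By (14), each additional commutator costs a factor $\varrho$. We obtain
$$[\![aD_\flat]\!]_{-1\to1}+[\![vP_\sharp]\!]_{-1\to1}\lessapprox\|c\|,\qquad[\![v^2Q]\!]_s\lessapprox\tau\|c\|^2,\qquad[\![\mathcal P_2]\!]_s\lessapprox M^{-1/2}\|c\|^2(1+\|c\|). \tag{17}$$

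In case (b) we refine the first bound. Let $\mathcal P_*$ be the Hermitian matrix whose only entries are $-\alpha_j\chi_je^{-i\Omega_jt}D_{jm}$ at the positions $(j,m)$, and their conjugates at $(m,j)$. Since $h\le\tau$, the kernel of the $(j,m)$ part is $\lessapprox\tau c_jG_j(\omega)^{1/2}G_m(\omega')^{1/2}$. So $[\![\mathcal P_*]\!]_s\lessapprox\tau B$.

Subtracting $\mathcal P_*$ removes exactly the terms $n=j$, $k=m$ from the forms $\mathcal T_{\lambda_m-\xi}$. Moreover,
$$\sum_{k\ne m}(1+|\lambda_m-\xi-\lambda_k|)^{-1}\lessapprox(1+|\xi|)/m .$$
Lemma 7 therefore gives
$$[\![-aD_\flat+vP_\sharp-\mathcal P_*]\!]_s\lessapprox\|c\|_\infty+B(\tau m)^{-1/2}\lessapprox\|c\|_\infty+M^{-1/3}. \tag{18}$$
Thus $[\![\mathcal P]\!]_s\lessapprox\delta$ in case (a), and $[\![\mathcal P]\!]_s\lessapprox\tau B^2+\|c\|_\infty+M^{-1/3}$ in case (b). Both bounds tend to $0$.

**Step 3: the model.** Fix a compactly supported cutoff $\zeta$, of Gevrey order less than $3/2$ and equal to $1$ on $[0,1]$. Define
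$$(\mathcal J_\pm f)(t)=\zeta(t)e^{\pm t}e^{-itH}f,\qquad(\mathcal GF)(t)=-i\int_{-\infty}^te^{-(1+iH)(t-t')}F(t')\,dt' .$$
The operator $\mathcal G$ is the Fourier multiplier $(\omega+i-H)^{-1}$, whose entries are $\lesssim G_n(\omega)$ on $I$. Let $\Theta$ be the projection on time frequencies in $I$.

The $n$-th component of $\widehat{\mathcal J_\pm f}$ is $O(|f_n|e^{-|\omega-\lambda_n|^{2/3}})$. Also $\varpi(\omega)^{\pm1}\lesssim e^{\pm n/M}\varpi(\omega-\lambda_n)$. Hence
$$|\Pi_{\le N}\mathcal J_+^*\Theta\mathcal A\Theta\mathcal J_-|_{s\to s'}\lesssim[\![\mathcal A]\!]_{s\to s'},\qquad[\![\mathcal A\Theta\mathcal G\mathcal A']\!]_s\lesssim[\![\mathcal A]\!]_s[\![\mathcal A']\!]_s. \tag{19}$$
For $f\in\mathcal X$ we can therefore define
$$Z=\sum_{d\ge0}(\Theta\mathcal G\mathcal P)^d\,\Theta\mathcal J_-f,\qquad S_\flat f=f-i\,\Pi_{\le N}\mathcal J_+^*\Theta\mathcal PZ .$$
This depends continuously on the pulse. We check that it is a model, taking $|f|_0=1$.

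On $I$ we have $\|\varpi G^{-1/2}\hat Z\|_{L^2\ell^2}\lesssim1$ and $G_n^{-1/2}\gtrsim n/N$. So $\varpi\hat Z$ is $O(N)$ in $L^2\mathcal H^1$. The operator $P$ maps $\mathcal H^1$ to $L^2$, and $\|P_\flat\|\lesssim N$. It follows from (15) and (16) that
$$\|\varpi\,\widehat{\mathcal PZ}\|_{L^2(\mathbb R;\ell^2)}\lesssim M^C. \tag{20}$$

Put $\tilde Z=\mathcal J_-f+\mathcal G\mathcal PZ$, so that $Z=\Theta\tilde Z$. Outside $I$ we have $\varpi\ge e^{\log^2M}$. The multiplier $\mathcal G$ has norm $\lesssim1+\sqrt{|\omega|}$ from $L^2$ to $\mathcal H^1$. So (20) shows that $\tilde Z-Z$ is negligible in $L^2\mathcal H^1$.

On $[0,1]$, the function $\tilde z=e^t\tilde Z$ satisfies
$$i\tilde z'=(H+\mathcal P)\tilde z+e^t\mathcal P(Z-\tilde Z),\qquad\tilde z(0)=f,\qquad e^{iH}\tilde z(1)=f-i\mathcal J_+^*\mathcal PZ .$$
The source is negligible in $L^2L^2$. Undo the unitary change of variables and apply Duhamel's formula to (1). This shows that $S[u]f-e^{iH}\tilde z(1)$ is negligible in $L^2$.

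By (20), inserting $\Theta$ and $\Pi_{\le N}$ changes $\mathcal J_+^*\mathcal PZ$ negligibly in $L^2$. So $S[u]f-S_\flat f$ is negligible in $L^2$. By (13) it is $O(M^C)$ in $\mathcal H^4$. By interpolation it is negligible in $\mathcal H^3$.

**Step 4: expansion.** By (19), the terms $d\ge1$ contribute $O([\![\mathcal P]\!]_s^2)$ to $S_\flat$. On $\mathcal X$, the operators $(1-\Theta)\mathcal J_\pm$ are $O(e^{-N})$. So in the term $d=0$ we may drop $\Theta$, with a negligible error in all the norms $|\cdot|_{s\to s'}$. Since $P_\sharp$ compresses to $0$ on $\mathcal X$,
$$|S_\flat-1-\mathcal L_\flat+i\tilde K|_s\lesssim[\![\mathcal P]\!]_s^2+[\![\mathcal P_2]\!]_s+O(M^{-\infty}),\qquad\tilde K_{nk}=Q_{nk}\,\widehat{v^2}(\lambda_n-\lambda_k).$$
Together with (17) and (19), this proves (a).

In case (b), the contribution of $\mathcal P_*$ to $\mathcal L_\flat$ is exactly $X=X(m,b)$. So (18) bounds $\mathcal L_\flat-X$.

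Let $K$ be the compression of $\tilde K-\kappa$ to $n,k\le\sqrt M$. The remaining diagonal entries of $\tilde K-\kappa$ are $O(M^{-1/2})$, because $Q_{nn}=\frac1\pi\int Q+O(1/n)$. The remaining off-diagonal entries have $|\lambda_n-\lambda_k|\gtrsim\sqrt M$. After inserting the weights, they are
$$\lesssim(1+|n-k|)^{-2}\,(v^\#*v^\#)(\lambda_n-\lambda_k).$$

Expand this convolution using (15). The terms pairing $\Omega_j$ with $-\Omega_j$ are negligible at frequencies $\gtrsim\sqrt M$. The other terms sum to $\lessapprox\|c\|_\infty^2$, by (10) and the bound $h*h(\xi)\lesssim(1+|\xi|)^{-1}$. Hence
$$|\tilde K-\kappa-K|_s\lessapprox\|c\|_\infty^2+M^{-1/2}.$$
Finally, $\kappa$, $|K|_s$ and $|X|_s$ are all $\lessapprox\tau B^2$. Replacing $1-i\kappa-iK+X$ by the product of exponentials costs $\lessapprox(\tau B^2)^2$. ∎

## 5. Fast rotations

**Proposition 8.** *Let $(m_l,b_l)$, $1\le l\le R$, be stars with $\|b_l\|\le\pi$ and with all coefficients of $b_l$ of size $O(\beta)$. Assume*
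$$\beta\ge M^{-1/20},\qquad\delta:=M^{13\eta}R^7\beta^{1/2}\le M^{-\eta}.$$
*Then a concatenation of star pulses, of total duration $M^{-\eta}$, has a model satisfying*
$$\big|S_\flat-e^{-i\kappa}\,W\,e^{X(m_R,b_R)}\cdots e^{X(m_1,b_1)}\big|_s\le\delta,\qquad|S_\flat|_s\le M^{4\eta}R^2\qquad(s=0,1).$$
*Here $\kappa$ is real, and $W$ is a unitary that acts only on the modes $n\le\sqrt M$. The control, its model and $\kappa$ depend continuously on the $b_l$. Multiplying the $b_l$ by unimodular constants changes $\kappa$ negligibly.*

*Proof.* Let $J=\lceil\beta^{-1/2}\rceil$ and $\tau=M^{-\eta}/(RJ)$. For each $l$, apply $J$ pulses of duration $\tau$ for the star $(m_l,b_l/J)$. We adjust the phases of the coefficients of $b_l$ to the starting time of each pulse, using (6).

The hypotheses give $R\le M^{1/280}$ and $\tau\ge M^{-1/30}$. Proposition 6(b) applies with
$$B=M^{2\eta}R,\qquad\tau B^2=M^{3\eta}R/J,\qquad\|c\|_\infty\lessapprox B\beta .$$
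Each pulse has error $\lessapprox M^{6\eta}R^2\beta$. So the errors sum to $\mathcal E\lessapprox M^{6\eta}R^3\beta^{1/2}$. The total value $\mathcal V$ of $\int v^2$ is $\lessapprox M^{3\eta}R^2$.

We next bound products of consecutive ideal factors $e^{-i\kappa}e^{-iK}e^X$. The matrices $K$ and $X$ act on disjoint sets of modes. A product of factors $e^X$ is unitary and acts on $(M^{1-\eta},4M]$, so its norm $|\cdot|_s$ is $\lesssim M^\eta$. A product of factors $e^{-iK}$ is bounded in $|\cdot|_0$.

To bound the latter in $|\cdot|_1$, use the weight $w(n)=1/(n+n_1)$ with $n_1=(1+\mathcal V)\log M$. Since $|w(n)/w(k)-1|\le|n-k|/n_1$, each pulse satisfies
$$\|wKw^{-1}-K\|\lesssim\frac{\log M}{n_1}\int v^2 .$$
As $K$ is Hermitian, all products of the $e^{-iK}$ are $O(1)$ for the weight $w$. Hence they are $O(n_1)$ for the weight $1/n$.

Thus all consecutive ideal products are bounded by some $\Gamma\lessapprox M^{3\eta}R^2$. Expanding the product of the models, its distance to the ideal product is at most
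$$\Gamma(e^{\Gamma\mathcal E}-1)\lessapprox M^{12\eta}R^7\beta^{1/2}.$$
The same holds for partial products. By telescoping and (13), the product of the models is a model.

For the last claim, write $v=v_++\bar v_+$ for one pulse, with $v_+$ linear in $b$. The integral $\int|v_+|^2$ is unchanged by a unimodular factor. The integral $\int v_+^2$ is negligible, since the $\Omega_j$ have the same sign and size $\gtrsim M^2$. ∎

**Lemma 9.** *Let $\Sigma\subset(M^{1-\eta},2M+2]$ consist of at least three integers of the same parity. Let $f,g$ live on $\Sigma$ and have equal norms. Then some product of $O(|\Sigma|)$ star rotations $e^{X(m,b)}$ maps $f$ to $g$ and fixes every $\varphi_n$ with $n\notin\Sigma$. Each $b$ has norm at most $\pi$ and coefficients $O(M^{-1/2})$.*

*The stars depend continuously on $(f,g)$ as long as one chosen coefficient of $f$ and one of $g$ stay nonzero. Multiplying $g$ by a unimodular constant only multiplies the vectors $b$ by unimodular constants.*

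*Proof.* Let $n,n'\in\Sigma$ be distinct. Let $y$ be the normalized indicator of the integers in $(3M,4M]$ congruent to $n+p_*$ mod $2$. The star rotation $Y=e^{X(n,\pi y/2)}$ maps $\varphi_n$ to $y$ and fixes $\varphi_{n'}$. So for $z\in\mathbb C$,
$$e^{X(n',z\varphi_n)}=Y^{-1}e^{X(n',zy)}Y .$$
Thus every such two-level rotation with $|z|\le\pi$ is a product of three star rotations.

Suppose $f_{n'}\ne0$, and write $f_n/f_{n'}=te^{i\phi}$ with $t\ge0$. The choice $z=-e^{i\phi}\arctan t$ moves the mass of level $n$ to level $n'$. It is continuous in $f$, and unchanged if $f$ is multiplied by a phase.

In this way, gather $f$ into its chosen level. Move it to the chosen level of $g$ by two quarter turns through a third level, and adjust the phase in the second turn. Finally, apply the inverse of the rotations that gather $g$. ∎

## 6. Absorbing errors into twelve levels

Put $M'=M\exp(-(\log M)^{9/10})$. Then $M/M'\lessapprox1$.

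**Lemma 10.** *There is a set $\mathcal M\subset[M'/2,M']$ of six even and six odd integers with the following property. For each $n\notin\mathcal M$ there is $m(n)\in\mathcal M$ such that $|D_{n,m(n)}|\gtrsim nM'$ and $\Omega_n=\lambda_n-\lambda_{m(n)}$ satisfies, for all $k\ge1$,*
$$|\Omega_n+(\lambda_k-\lambda_m)|\ge M^{1/10}\quad(m\in\mathcal M),\qquad|\Omega_n-(\lambda_k-\lambda_m)|\ge M^{1/10}\quad(m\in\mathcal M,\ m\ne m(n)).$$

*Proof.* Take twelve intervals in $[M'/2,M']$, of length $M'/100$ and at mutual distance at least $M'/100$. Choose $m_1,\dots,m_{12}$ independently and uniformly in these intervals, six among the even integers and six among the odd ones.

Fix $n$. At least five indices $j$ have the parity that maximizes $|\gamma_n^\pm|$ and an interval at distance at least $M'/200$ from $n$. Call them *eligible*. By (4), they satisfy $|D_{n,m_j}|\gtrsim nM'$.

For eligible $j$, let $\mathcal C_n(j,l)$ be the event that $n\ne m_l$ and one of the required inequalities fails for $m(n)=m_j$, $m=m_l$ and some $k$.

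If $n>M^2$, this is impossible. The first inequality is then clear. A failure of the second would force $k\ne n$, and then $|\lambda_n-\lambda_k|\ge2M^2-O(1)$ is too large.

Let $n\le M^2$, and condition on all variables except $m_j$. On the event, $k\lesssim M^2$, and one of
$$k^2+m_j^2,\qquad k^2-m_j^2,\qquad k^2-2m_j^2$$
lies in a fixed set of $O(M^{1/10})$ integers. The first and third expressions never vanish. In the second case the value is $m_l^2-n^2+O(M^{1/10})$, which is nonzero because $n\ne m_l$. By (D), the conditional probability of $\mathcal C_n(j,l)$ is $\lessapprox M^{-9/10}$.

If $n\notin\mathcal M$ has no valid choice of $m(n)$, then three events $\mathcal C_n(j_1,l_1)$, $\mathcal C_n(j_2,l_2)$, $\mathcal C_n(j_3,l_3)$ occur with $j_2\notin\{j_1,l_1\}$ and $j_3\notin\{j_1,l_1,j_2,l_2\}$. Integrating in $m_{j_3}$, then $m_{j_2}$, then $m_{j_1}$ shows that this has probability $\lessapprox M^{-27/10}$. The sum over $n\le M^2$ tends to $0$. ∎

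Fix such a set for each $M$, and let $E=E(M)$ be the span of the $\varphi_m$, $m\in\mathcal M$. A vector $\Phi\in E$ is *$\epsilon$-balanced* if $\epsilon\le|\Phi_m|\le1/\epsilon$ for all $m\in\mathcal M$. The number $\epsilon>0$ is always fixed independently of $M$.

For balanced $\Phi$ and $e\in E^\perp\cap\mathcal H^3$, let $u_{\Phi,e}=a''$, where
$$a=2\operatorname{Re}\sum_{n\notin\mathcal M}\frac{i\,e_n}{D_{n,m(n)}\Phi_{m(n)}}\,\chi_{n,\tau_M}(t)\,e^{-i\Omega_nt}.$$
We claim that, with an absolute exponent $C$,
$$\|u_{\Phi,e}\|_{L^2}\lesssim M^C\|e\|_3,\qquad\|e+\mathcal L[u_{\Phi,e}]\Phi\|_3\lesssim\exp(-M^{1/20})\,\|e\|_3. \tag{21}$$
The first bound follows from (9) and Plancherel's theorem. Indeed $\Omega_n^2/n\lesssim M^4n^3$, and the $\Omega_n$ form at most twelve uniformly separated sequences.

For the second, (8) gives $(\mathcal L\Phi)_k=i\sum_mD_{km}\Phi_m\hat a(\lambda_k-\lambda_m)$. By (9), the terms with frequency $+\Omega_n$ and $m=m(n)$ sum to exactly $-e_k$. Every other term has a detuning $\xi=\lambda_k-\lambda_m\mp\Omega_n$ with $|\xi|\ge M^{1/10}$. Its contribution to $k^3|(\mathcal L\Phi)_k|$ is
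$$\lesssim M^C(1+|\xi|)^2e^{-|\tau_M\xi|^{2/3}}\,n^3|e_n| ,$$
because $k^2\lesssim n^2+M^2+|\xi|$. Schur's test now gives (21).

**Proposition 11.** *Fix $A$. Let $\Phi$ be balanced, let $e\in\mathcal X$ satisfy $|e|_1\le M^{-10\eta}$, and let $g$ be low with $\|g\|\le2$. Then a fixed number of slow pulses gives*
$$S[u](\Phi+e+g)=\Phi'+g'+r,$$
*where $\Phi'\in E$, $g'$ is low, and*
$$\|\Phi'-\Phi\|\lesssim M^{-10\eta},\qquad\|g'\|\le(1+O(M^{-\infty}))\|g\|,\qquad\|r\|_3\le M^{-A}.$$
*All these objects depend continuously on $(\Phi,e,g)$.*

*Proof.* Suppose $|e|_1\le\delta\le M^{-10\eta}$, with $\delta$ a fixed power of $M$. Move the $E$-component of $e$ into $\Phi$. Then $u_{\Phi,e}$ is a slow pulse with $\|c\|\lessapprox|e|_1\le\delta$.

Let $S_\flat$ be its model, and put $g'=\Pi_{\le M^{1-\eta}}S_\flat g$. Then $S_\flat(\Phi+e+g)=\Phi+e'+g'$, where
$$e'=(e+\mathcal L_\flat\Phi)+\mathcal L_\flat e+(S_\flat-1-\mathcal L_\flat)(\Phi+e)+\Pi_{>M^{1-\eta}}(S_\flat-1)g .$$
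We estimate the four terms in $|\cdot|_1$. The first is negligible by (21). The next two are $\lessapprox\delta^2$ by Proposition 6(a), since $|\Phi|_1\lessapprox1$. For the last, $|g|_{-1}\lesssim M^{-\eta}$, and $\ell(n)\le M^\eta$ for $n>M^{1-\eta}$. So it is $\lessapprox M^{-\eta}\delta+M^\eta\delta^2$.

Hence $|e'|_1\le M^{-\eta/2}\delta$. Iterate until $\delta\le M^{-A-4}$. The vector $r$ consists of the last $e'$ and the negligible model errors. ∎

**Lemma 12.** *There is an absolute constant $A_0$ with the following property. If $\Phi$ is balanced and $\|r\|_3\le M^{-A_0}$, there is $u\in L^2(0,\tau_M)$, continuous in $(\Phi,r)$, such that $S[u](\Phi+r)$ lies in $E$ and is within $1/M$ of $\Phi$.*

*Proof.* Consider the map
$$y\mapsto y+\Pi_{E^\perp}S[u_{\Phi,y}](\Phi+r)$$
on the ball of radius $2M^{-A_0}$ in $E^\perp\cap\mathcal H^3$. Its value at $0$ is $\Pi_{E^\perp}r$. By (21) and the analyticity of $S$, its Lipschitz constant is $\lesssim\exp(-M^{1/20})+M^{C'-A_0}$, with $C'$ absolute. For large $A_0$ it is a uniform contraction of the ball, and its fixed point gives the control. ∎

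## 7. Descent through the scales

**Proposition 13.** *Fix $A$ and $\epsilon>0$. Let $f$ live on $(M^{1-\eta},M]$, with even and odd parts of norms in $[\epsilon,2]$. Let $g$ be low, with $\|g\|\le1$. Then pulses of total duration $O(\tau_M)$ give*
$$S[u](f+g)=\Phi+g'+r,\qquad\Phi\in E,\quad g'\text{ low},\quad\|g'\|\le(1+1/M)\|g\|,\quad\|r\|_3\le M^{-A}.$$
*Moreover $\|\Phi-\Phi^*\|\lesssim M^{-10\eta}$ for some $\Phi^*\in E$ whose coefficients have constant modulus on each parity class of $\mathcal M$. The even and odd parts of $\Phi^*$ have the same norms as those of $f$, possibly interchanged.*

*Proof.* We first flatten $f$. In each parity class, choose $\lceil4M^{1/500}\rceil$ indices in $(M^{1-\eta},M]$ that include all those with $|f_n|>M^{-1/1000}$. By Lemma 9, we can spread the mass on these indices evenly among them. This replaces $f$ by a vector $\tilde f$ whose coefficients are all at most $M^{-1/1000}$ in modulus.

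Apply Proposition 8 to these rotations, with $R\lesssim M^{1/500}$ and $\beta=M^{-1/20}$. The error is $\delta\le M^{-1/100}$.

Next let $y$ be the even or the odd part of $\tilde f$. Choose $m\in(2M,2M+2]$ of the parity that makes $(m,-\frac\pi2y/\|y\|)$ a star. Its rotation maps $y$ to $\|y\|\varphi_m$. Do this for both parts. Then use Lemma 9 to spread each of the two levels evenly over the six elements of $\mathcal M$ of the same parity.

Apply Proposition 8 to this second group of rotations, with $R=O(1)$ and $\beta=M^{-1/1000}$. The error is $\delta\lesssim M^{-37\eta}$, and the model has norm $\lesssim M^{4\eta}$.

Let $S_\flat$ be the product of the two models. Since $|f|_1,|\tilde f|_1\lesssim M^\eta$, we get $|S_\flat f-\Phi^*|_1\lesssim M^{-36\eta}$, where $\Phi^*$ includes the global phase. The ideal operators preserve the space of low vectors. The bounds with $s=0$ therefore give
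$$|\Pi_{>M^{1-\eta}}S_\flat g|_1\lesssim M^\eta M^{-37\eta}.$$
Take for $e$ the sum of these two errors, and apply Proposition 11 with $A+1$ in place of $A$. ∎

**Proposition 14.** *Let $\psi_0\in\mathcal S$ and $T>0$. There is $\epsilon>0$ such that, for every sufficiently large $M_0$, some $u\in L^2(0,T)$ makes $S[u]\psi_0$ an $\epsilon$-balanced vector of $E(M_0)$.*

*Proof.* By Lemma 5, we may assume that $\psi_0$ lives on a finite set. Such a function cannot vanish on an interval: applying a polynomial in $-\partial_x^2+V$ would make an eigenfunction vanish there. So $\int\zeta_0|\psi_0|^2>0$.

Define scales $M_0<M_1<\cdots$ by $M_j'=M_{j-1}$. Then $\log M_j-\log M_{j-1}=(\log M_j)^{9/10}$. Hence $(\log M_j)^{1/10}\ge(\log M_0)^{1/10}+j/10$, and
$$\sum_j\tau_{M_j}+\sum_jM_j^{-\eta}\longrightarrow0\quad\text{as }M_0\to\infty. \tag{22}$$

Fix a large $M_0$, and apply Lemma 4 at a scale $M_J$ with $J$ large. The result is $f^J+g^J$, plus an error that is negligible at that scale. Here $f^J$ lives on $(M_J^{1-\eta},M_J]$, and $g^J$ is low with $\|g^J\|\to0$ as $J\to\infty$. The even and odd parts of $f^J$ have norms at least some $\epsilon_1>0$ that depends only on $\psi_0$.

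Apply Proposition 13 successively at the scales $M_J,\dots,M_0$, with $A=A_0+15$. After the step at scale $M_j$, set aside the error $r$. For $j\ge1$, continue with
$$f^{j-1}=\Phi+\Pi_{>M_{j-1}^{1-\eta}}\,g',\qquad g^{j-1}=\Pi_{\le M_{j-1}^{1-\eta}}\,g' .$$
The vector $\Phi$ lives on $[M_{j-1}/2,M_{j-1}]$, and $g'$ lives strictly below this interval. So $f^{j-1}$ lives on the required band. The smaller of its two parity norms is at least that of $f^j$, minus $O(M_j^{-10\eta})$. By (22) these norms stay above $\epsilon_1/2$, and by unitarity they stay below $2$. Also $\|g^j\|\le2\|g^J\|$ throughout.

The final state is $\Phi+g'+r$, where $\Phi\in E(M_0)$ is balanced with a constant depending only on $\epsilon_1$. Apply (13) to the whole control that follows each error. This gives
$$\|r\|_3\lesssim\sum_jM_j^{14-A}\lesssim M_0^{-A_0-1},\qquad\|g'\|_3\le2M_0^3\,\|g^J\| .$$
For $J$ large, $\|g'+r\|_3\le M_0^{-A_0}$, and Lemma 12 brings the state exactly into $E(M_0)$. By (22), the total time tends to $0$ as $M_0\to\infty$, uniformly in $J$. We extend the control by zero. ∎

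## 8. Joining two balanced states

**Proposition 15.** *Fix $\epsilon,T>0$. For large $M$ and any $\epsilon$-balanced unit vectors $\Phi^0,\Phi^1\in E(M)$, some $u\in L^2(0,T)$ satisfies $S[u]\Phi^0=\Phi^1$.*

*Proof.* Let $\mathcal B$ be the set of unit vectors $\Phi\in E$ with $\|\Phi-\Phi^1\|\le M^{-\eta}$. We construct controls $u_\Phi$, continuous in $\Phi\in\mathcal B$ and of a common duration $O(\tau_M)$, such that
$$S[u_\Phi]\Phi^0\in E,\qquad\|S[u_\Phi]\Phi^0-\Phi\|\lesssim M^{-10\eta}. \tag{23}$$

This suffices. Project the sphere of $E$ orthogonally onto its real tangent space at $\Phi^1$. Then $\mathcal B$ becomes a ball of radius $\asymp M^{-\eta}$. The endpoint map becomes a continuous map $\Psi$ with $\Psi(y)-y=O(M^{-10\eta})$. Brouwer's theorem, applied to $y\mapsto y-\Psi(y)$, gives a zero of $\Psi$, which is a control reaching $\Phi^1$.

**States of prescribed parity.** Lemma 9 preserves $\operatorname{par}$, so we need a way to change it. On $\mathcal B\cup\{\Phi^0\}$ we have $|\operatorname{par}|\le1-\epsilon^2$.

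Choose $w\in C_c^\infty(0,\pi/2)$ with $\|w\|^2=1/2$, supported near a point where $\mu_o\ne0$. Fix $m\in\mathcal M$, and define the unit vectors
$$F_\theta=e^{-i\theta\mu}(1+\sigma)(e^{imx}w).$$
They satisfy
$$\langle\sigma F_\theta,F_\theta\rangle=\rho(\theta):=2\int|w|^2\cos(\theta\mu_o)\,dx .$$
On the interval $0<\theta<\pi/\max_{\operatorname{supp}w}|\mu_o|$ we have $\rho'<0$. If the support of $w$ is small enough, the range of $\rho$ on this interval contains $[-1+\epsilon^2,1-\epsilon^2]$. The function $\rho$ does not depend on $M$. Put
$$\theta_0=\rho^{-1}(\operatorname{par}\Phi^0),\qquad\theta(\Phi)=\rho^{-1}(\operatorname{par}\Phi).$$

We have $\|(H-m^2)^kF_\theta\|\lesssim_km^k$. So, up to a negligible error, $F_\theta$ lives on $\Sigma=\{n:|n-m|\le M^\eta\}$. Restrict $F_\theta$ to $\Sigma$, and rescale its even and odd parts to obtain a unit vector $y_\theta$ with $\operatorname{par}y_\theta=\rho(\theta)$. By (2), $\|y_\theta-F_\theta\|\lesssim M^{-1/2}$ for the values of $\theta$ in use.

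Each parity part of $y_{\theta(\Phi^1)}$ has a coefficient of size $\gtrsim M^{-\eta/2}$. On $\mathcal B$, the vector $y_{\theta(\Phi)}$ varies by $O(M^{-\eta})$. So these two coefficients never vanish.

**Step 1.** Use Lemma 9 and Proposition 8 at the slightly smaller scale $M_-=M/\log^3M$, with $R\lesssim M^\eta$ and $\beta=M_-^{-1/20}$. At time $t_1=M_-^{-\eta}$, we reach a constant phase times $e^{it_1H}y_{\theta_0}$, plus an error $e$ and a negligible error. The vector $e$ lives on $n\le M/\log M$ and satisfies $M\|e\|_{-1}\lessapprox M^{-1/50}$. This step does not depend on $\Phi$.

**Step 2.** Let $\theta=\theta(\Phi)$, $\tau=M^{-3/2}$ and $t_2=t_1+\tau$. Apply the control
$$u(t)=(\theta-\theta_0)\,\tau^{-1}\chi\big((t-t_1)/\tau\big).$$
With $v(t)=\int_{t_1}^tu$, the function $e^{-im^2(t-t_1)}F_{\theta_0+v(t)}$ solves (1) up to a source of size $O(M)$. So the propagator maps $y_{\theta_0}$ to $e^{-im^2\tau}y_\theta+O(M^{-1/2})$ in $L^2$.

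Apply Lemma 3(b) with $\Omega=M^{3/2}$ and $\lambda=\lambda_n$. Up to a negligible error, the image of each $\varphi_n$ with $n\le M$ lives on $\{k:|\lambda_k-\lambda_n|\le M^{8/5}\}$. Hence, up to negligible errors, the $O(M^{-1/2})$ term lives on $[M'/4,2M']$ and the image of $e$ lives on $n\le M$. By Lemma 3(a), the $\mathcal H^{-1}$ norm of $e$ grows by at most a constant factor.

For vectors living on $n\le M$ we have $|\cdot|_1\asymp M\|\cdot\|_{-1}$. So the state is now
$$e^{i\kappa_0}e^{it_2H}y_\theta+e'+\text{negligible},\qquad|e'|_1\lessapprox M^{-1/50}.$$
Here $\kappa_0$ is independent of $\Phi$, and every term is continuous in $\Phi$.

**Step 3.** At scale $M$, Lemma 9 gives $O(M^\eta)$ star rotations that map $e^{i\kappa_0}e^{it_2H}y_\theta$ to $\Phi$, continuously in $\Phi$. Let $\kappa(\Phi)$ be the phase that Proposition 8, with $\beta=M^{-1/20}$, attaches to them.

Use instead the rotations with target $e^{i\kappa(\Phi)}\Phi$. By the last statements of Lemma 9 and Proposition 8, their phase differs negligibly from $\kappa(\Phi)$. The resulting state is
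$$\Phi+e''+\text{negligible},\qquad|e''|_1\lessapprox M^{6\eta-1/50}.$$

**Step 4.** Apply Proposition 11 with $g=0$ and $A=A_0+1$, and then Lemma 12. Both are continuous in the data. This gives (23). ∎

### End of the proof of Theorem 1

Let $\psi_0,\psi_1\in\mathcal S$ and $T>0$. The set of $\epsilon$-balanced unit vectors of $E(M)$ is invariant under $e^{itH}$ and under complex conjugation. So Propositions 14 and 15 hold equally for the solutions of (1) themselves.

Apply Proposition 14 to $\psi_0$ and to $\overline{\psi_1}$, with time $T/3$ and the same large scale $M$. They are steered to balanced vectors $\Phi^0$ and $\Phi^1$ of $E(M)$.

If $\psi(t)$ solves (1) with control $u(t)$, then $\overline{\psi(T/3-t)}$ solves it with control $u(T/3-t)$. Hence $\overline{\Phi^1}$ can be steered to $\psi_1$ in time $T/3$. By Proposition 15, $\Phi^0$ can be steered to $\overline{\Phi^1}$ in time $T/3$. The concatenation of the three controls steers $\psi_0$ to $\psi_1$ in time $T$. ∎

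## References

[BMS] J. M. Ball, J. E. Marsden, M. Slemrod, Controllability for distributed bilinear systems, *SIAM J. Control Optim.* 20 (1982).

[Be] K. Beauchard, Local controllability of a 1-D Schrödinger equation, *J. Math. Pures Appl.* 84 (2005).

[BC] K. Beauchard, J.-M. Coron, Controllability of a quantum particle in a moving potential well, *J. Funct. Anal.* 232 (2006).

[BL] K. Beauchard, C. Laurent, Local controllability of 1D linear and nonlinear Schrödinger equations with bilinear control, *J. Math. Pures Appl.* 94 (2010).

[BMP] K. Beauchard, F. Marbach, T. Perrin, Small-time local control of a Schrödinger equation: a negative and a positive quadratic result, arXiv:2501.03882.

[BM] K. Beauchard, M. Morancey, Local controllability of 1D Schrödinger equations with bilinear control and minimal time, *Math. Control Relat. Fields* 4 (2014).

[BP1] K. Beauchard, E. Pozzoli, Examples of small-time controllable Schrödinger equations, arXiv:2407.05698.

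[BP2] K. Beauchard, E. Pozzoli, Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms, arXiv:2410.02383.

[BBS] I. Beschastnyi, U. Boscain, M. Sigalotti, An obstruction to small-time controllability of the bilinear Schrödinger equation, arXiv:1911.12994.

[Bg] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, *Geom. Funct. Anal.* 3 (1993).

[Bo1] M. Bournissou, Quadratic behaviors of the 1D linear Schrödinger equation with bilinear control, *J. Differential Equations* 351 (2023).

[Bo2] M. Bournissou, Small-time local controllability of the bilinear Schrödinger equation, despite a quadratic obstruction, thanks to a cubic term, arXiv:2203.03955.

[BCC] N. Boussaïd, M. Caponigro, T. Chambrion, Small time reachable set of bilinear quantum systems, *Proc. 51st IEEE Conference on Decision and Control* (2012).

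[BDR] R. Buffe, A. Duca, T. Robert, Low-regularity evolution and control for the nonlinear Schrödinger equation with singular bilinear interactions, arXiv:2611.33122.

[Co] J.-M. Coron, On the small-time local controllability of a quantum particle in a moving one-dimensional infinite square potential well, *C. R. Math.* 342 (2006).

[DN] A. Duca, V. Nersesyan, Bilinear control and growth of Sobolev norms for the nonlinear Schrödinger equation, *J. Eur. Math. Soc.*

[FR] H. O. Fattorini, D. L. Russell, Exact controllability theorems for linear parabolic equations in one space dimension, *Arch. Rational Mech. Anal.* 43 (1971).

[Gh] T. Gherdaoui, Small-time local controllability of the multi-input bilinear Schrödinger equation thanks to a quadratic term, arXiv:2407.07446.

[MN] M. Morancey, V. Nersesyan, Simultaneous global exact controllability of an arbitrary number of 1D bilinear Schrödinger equations, *J. Math. Pures Appl.* 103 (2015).

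[MS] J. R. Morris, B. W. Shore, Reduction of degenerate two-level excitation to independent two-state systems, *Phys. Rev. A* 27 (1983).

[N1] V. Nersesyan, Global approximate controllability for Schrödinger equation in higher Sobolev norms and applications, *Ann. Inst. H. Poincaré C* 27 (2010).

[N2] V. Nersesyan, Small-time global exact controllability of nonlinear Schrödinger equations on the circle with bilinear controls, arXiv:2611.29575.

[Ro] P. Rouchon, Control of a quantum particle in a moving box, Technical report A/325, École des Mines de Paris (2002).
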